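# Explicit Kashin splittings by sign matrices, up to powers of log log k

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct, in deterministic polynomial time, a $k\times k$ sign matrix $B$ such that the row space of $[\sqrt k I,B]$ and its orthogonal complement both have Euclidean distortion $(\log\log k)^{O(1)}$ in $L_1^{2k}$. With $k^\gamma$ random bits, for any fixed $\gamma>0$, the distortion is constant. We also construct, deterministically, subspaces of $L_1^k$ of dimension $(1-\eta)k$ and distortion $O_\eta(\sqrt{\log\log k})$. The best previous deterministic bound, even for a single subspace of proportional dimension, was $(\log k)^{O(\log\log\log k)}$.

## 1. Introduction

Logarithms are to base 2, and $L_p^N$ is $\mathbb R^N$ with the $L_p$ norm of the uniform probability measure. The *distortion* of a subspace $X\subset\mathbb R^N$ is
$$\Delta(X)=\max_{0\ne x\in X}\|x\|_{L_2^N}/\|x\|_{L_1^N}.$$

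Kashin [Ka] proved that $\mathbb R^{2k}$ is an orthogonal sum of two $k$-dimensional subspaces of bounded distortion. Schechtman [Sc] proved that a random $B\in\{\pm1\}^{k\times k}$ satisfies, with probability at least $1-e^{-ck}$,
$$K^{-1}\le\|aA\|_{L_1^{2k}}\le\|aA\|_{L_2^{2k}}\le C\qquad(a\in S^{k-1})\tag{1}$$
for both $A=[\sqrt kI,B]$ and $A=[-B^T,\sqrt kI]$, where $K$ and $C$ are absolute constants. This uses $k^2$ random bits. His stated motivation was the search for an explicit splitting.

### Previous results

Later derandomizations concern a single subspace of $\mathbb R^k$ of dimension $(1-\eta)k$.

- Artstein-Avidan and Milman [AM] obtained bounded distortion with $O(k\log k)$ random bits, and Lovett and Sodin [LS] with $O(k)$ bits.
- Guruswami, Lee and Wigderson [GLW] obtained distortion $2^{O_\eta(1/\gamma)}$ with $k^\gamma$ bits. Indyk and Szarek [IS] recovered this by tensoring, and obtained almost isometric subspaces of small proportional dimension.
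- With no randomness, the best bound is $(\log k)^{O_\eta(\log\log\log k)}$, due to Guruswami, Lee and Razborov [GLR]. Indyk's explicit almost isometric subspaces [In] have sublinear dimension $k^{1-o(1)}$.

Explicit bounded distortion in proportional dimension is a long-standing open problem; see [Bh, §2] for a recent statement.

### New results

Each theorem below holds in two settings.

- **Deterministic:** no random bits are used, and $\Lambda=\log\log k$.
- **Few random bits:** for any $0<\gamma\le1$, at most $k^\gamma$ random bits are used, the success probability is at least $1-C\exp(-k^{c\gamma})$, and $\Lambda=\log(2/\gamma)$.

In both settings the running time is $k^{O(1)}$, and $c,C>0$ are absolute constants.

**Theorem 1.** For every $k\ge4$ one can construct $B\in\{\pm1\}^{k\times k}$ satisfying (1), for both choices of $A$, with $K=C\Lambda^C$.

**Theorem 2.** For $0<\eta\le1/2$ and $k\ge k_0(\eta)$ one can construct $X\subset\mathbb R^k$ with $\dim X\ge(1-\eta)k$ and $\Delta(X)\le\eta^{-C}\sqrt\Lambda$.

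Theorem 1 gives Schechtman's bounded-distortion splitting from $k^\gamma$ bits instead of $k^2$. With no randomness it loses only a power of $\log\log k$. I know of no earlier explicit splitting, of any form, with distortion $k^{o(1)}$ on both halves. Theorem 2 improves the bound of [GLR] to $O_\eta(\sqrt{\log\log k})$ and that of [GLW] to $O_\eta(\sqrt{\log(2/\gamma)})$. We do not obtain bounded distortion deterministically, and no exponent has been optimized.

### Method

The construction of [GLR] passes through about $\log\log k$ scales of sparsity, and the losses at these scales multiply. We work in the dual, where the task is to make every vector flat modulo $X^\perp$, as in the Kashin representations of [LV]. We split a vector by scale and flatten each piece completely in one step, using an extractor and a fourth-moment estimate. The losses then add. This proves Theorem 2 (§§3–4).

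To control a subspace and its complement together, we use a real analogue of Shor's quantum code [Sh], with rows and columns indexed by scales (§5). Two rounding procedures then produce a sign matrix (§6).

The use of extractors in this problem is due to Indyk [In], and local constraints on graphs are used in [GLR, GLW]. Encoding small groups and then redistributing their coordinates follows [AEL].

## 2. Preliminaries

Write $|x|$ for the Euclidean norm, $\|A\|$ for the operator norm, and $P_Y$ for the orthogonal projection onto $Y$. For $x\in\mathbb R^N$ put
$$\|x\|_{(p)}=\sqrt N\,\|x\|_{L_p^N}.$$
These norms increase with $p$, $\|x\|_{(2)}=|x|$, and $\langle x,y\rangle\le\|x\|_{(p)}\|y\|_{(p')}$ for conjugate exponents. The value of $C$ may change from line to line.

Call $Y\subset\mathbb R^N$ *$K$-flattening* ($K\ge1$) if every $u$ is congruent modulo $Y$ to some $f$ with $\|f\|_{(\infty)}\le K|u|$. By Hahn–Banach, this is equivalent to $\Delta(Y^\perp)\le K$. It implies
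$$|x|\le K\|x\|_{(1)}+2K|P_Yx|\qquad(x\in\mathbb R^N).\tag{2}$$

### The starter

Let $q$ be a power of two. A *starter* of size $q$ consists of:

- a subspace $E_0\subset\mathbb R^q$ with $\Delta(E_0),\Delta(E_0^\perp)\le C_0$;
- a $q\times q$ sign matrix whose first $m$ rows span a $(C_0q/m)$-flattening subspace, for each $1\le m\le q$.

For a suitable absolute $C_0$, at most $2q^2$ random bits give a starter with probability at least $1-Ce^{-c\sqrt q}$. The first item is Schechtman's theorem, in which the square root may be replaced by its integer part [Sc, §1]. For the second, the kernel of a random $m\times q$ sign matrix has distortion at most $C\sqrt{(q/m)\log(2q/m)}$ with probability at least $1-2e^{-cm}$ [MPT]. Take a union bound over $m\ge\sqrt q$. For smaller $m$ the trivial bound $\sqrt q$ suffices.

We may assume that $k$ is large. Fix a starter with
$$\tfrac12\sqrt{\log k}\le q\le k^{c_0},\qquad\text{and put}\qquad L=\log\frac{\log k}{\log q},$$
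where $c_0$ is a small absolute constant. Then $q$ is large and $2\le L=O(\log q)$. From now on, *explicit* means computable deterministically from the starter in time $k^{O(1)}$. Numerical precision is discussed in §7.

**It suffices to give explicit constructions with $L$ in place of $\Lambda$.** In the deterministic setting take $q\le\sqrt{\log k}$ and search through all $2^{O(q^2)}$ candidates for a starter. A distortion in $\mathbb R^q$ can be computed in time $2^{O(q)}$ by listing the vertices of the section of the cross-polytope. In the random setting take the largest power of two $q\le k^{c_0\gamma}$, so that $L=O(\log(2/\gamma))$. If this $q$ is less than $\frac12\sqrt{\log k}$, then $\log\log k=O(\log(2/\gamma))$, and we use the deterministic construction.

### Dual pairs

A *dual pair of type $(n,N)$* consists of two subspaces $R_+,R_-\subset\mathbb R^n\times\mathbb R^N$ such that
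$$\langle u,u'\rangle=\langle f,f'\rangle\qquad\text{whenever }(u,f)\in R_+,\ (u',f')\in R_-.$$
If $(u,f)\in R_\pm$, we call $f$ a *$\pm$representative* of $u$. The pair is *$K$-flat* if every $u$ has a representative of each sign with $\|f\|_{(\infty)}\le K|u|$.

Dual pairs are closed under direct sums, composition of relations, padding $f$ with zeros, and restricting $u$ to a coordinate subspace.

**Lemma 3.** There is an absolute power of two $h\ge4$ such that, for each fixed integer $t\ge1$ and $a=q^t$, the following are explicit:

1. for $0<\eta\le1/2$, an $\eta^{-C_t}$-flattening subspace of $\mathbb R^a$ of dimension at most $\eta a$;
2. $C_t$-flat dual pairs of types $(a/h^t,a)$ and $(a,h^ta)$.

*Proof.* We tensor, as in [IS].

(1) The first $\lfloor\eta q/t\rfloor$ rows of the starter span a $K$-flattening subspace with $K=2C_0t/\eta$. (If there are no such rows, then $\sqrt q\le K$.) Take the sum of copies of this subspace on all axis-parallel lines of $[q]^t$. Its dimension is at most $\eta a$.

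Flatten $u$ along each axis in turn. By induction, after $i$ steps each entry is at most $(K/\sqrt q)^i$ times the Euclidean norm of $u$ on the slice through that entry spanned by the first $i$ axes. So the sum is $K^t$-flattening.

(2) Take $h\ge4C_0^2$ and a set $I$ of $q/h$ coordinates. Since $\|1_Ix\|_{(1)}\le h^{-1/2}|x|$, we have $|x|\le2C_0\|1_{I^c}x\|_{(1)}$ on both $E_0$ and $E_0^\perp$. The subspaces
$$R_+=\{(x_I,1_{I^c}x):x\in E_0\},\qquad R_-=\{(-x_I,1_{I^c}x):x\in E_0^\perp\}$$
form a dual pair of type $(q/h,q)$.

Given $u\in\mathbb R^I$, extend the functional $1_{I^c}x\mapsto-\langle u,x_I\rangle$, $x\in E_0^\perp$, by Hahn–Banach. This gives $f$ supported off $I$ with $u+f\in E_0$ and $\|f\|_{(\infty)}\le2C_0|u|$. The other sign is symmetric, so the pair is $2C_0$-flat.

Applying this pair along each of $t$ axes gives the first type, by the estimate in (1). A direct sum of $h^t$ copies gives the second. ∎

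We also use the upper barrier method of Batson, Spielman and Srivastava [BSS].

**Lemma 4.** Fix $\sigma>0$, and suppose $c_1,\dots,c_T\in\mathbb R^M$ are chosen in turn. Before step $t$ one can compute a positive semidefinite $Q_t$ with $\operatorname{tr}Q_t\le1$ such that, if $c_t^TQ_tc_t\le\sigma$ at every step, then
$$\Big\|\sum_tc_tc_t^T\Big\|\le2\sigma(M+T).$$

*Proof.* Rescale so that $\sigma=1$. Let $A=\sum_{i<t}c_ic_i^T$ and $u=2(M+t-1)$. We maintain $\|A\|<u$ and $\operatorname{tr}(u-A)^{-1}\le1/2$. Then $G=(u+2-A)^{-1}$ satisfies $\operatorname{tr}G+2\operatorname{tr}G^2\le1/2$. Put $Q_t=G+G^2/(2\operatorname{tr}G^2)$.

If $c^TQ_tc\le1$, then $c^TGc<1$, so $u+2-A-cc^T$ is positive definite. By the Sherman–Morrison formula, the trace of its inverse is
$$\operatorname{tr}G+\frac{c^TG^2c}{1-c^TGc}\le\operatorname{tr}G+2\operatorname{tr}G^2\le\frac12.\qquad∎$$

## 3. Splitting a vector by scale

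A distribution has *min-entropy at least $\kappa$* if its atoms have mass at most $2^{-\kappa}$. A map $\mathrm{Ext}(x,y)$ is a *$(\kappa,\varepsilon)$-extractor* if its output is within $\varepsilon$ of uniform in total variation whenever $x\in\{0,1\}^\nu$ has min-entropy at least $\kappa$ and the seed $y$ is uniform and independent of $x$. We quote two polynomial-time constructions.

- **(E1)** [GUV] For fixed $\alpha>0$ and all $\kappa\le\nu$, there is a $(\kappa,\varepsilon)$-extractor with seed length $O(\log(\nu/\varepsilon))$ and at least $(1-\alpha)\kappa$ output bits.
- **(E2)** [GW; Va, Ch. 6] Expander walks give a $(\nu-d,\varepsilon)$-extractor with $\nu$ output bits and seed length at most $C_1(d+\log(1/\varepsilon))$, for $d\ge1$.

The next lemma combines them by standard composition arguments (see [Va]).

**Lemma 5.** For integers $d\ge1000\log(5/\varepsilon)$ and $0\le\mu\le\nu-1.01d$, there is a polynomial-time $(\nu-d,\varepsilon)$-extractor with $\mu$ output bits and seed length $O(\log(\nu/\varepsilon))$.

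*Proof.* Put $\varepsilon'=\varepsilon/5$, $C_2=\lceil4C_1\rceil+2$ and $\alpha=1/(200C_2)$. If $\nu\le C_2d$, then (E1) suffices. Otherwise write $x=(x_1,x_2)$, where $x_2$ has $C_2d$ bits.

We use the fact that conditioning on an $m$-bit random variable lowers min-entropy by at most $m+\log(1/\varepsilon')$, except with probability $\varepsilon'$. Indeed, the values of probability less than $\varepsilon'2^{-m}$ have total probability at most $\varepsilon'$.

Thus, except with probability $\varepsilon'$, the min-entropy of $x_2$ given $x_1$ is at least $(C_2-2)d$. Extract at least $2C_1d$ bits from $x_2$ by (E1). Use them as the seed of (E2) on $x_1$, whose min-entropy is within $d$ of its length. The output $z$ has $\nu-C_2d$ bits and is $3\varepsilon'$-close to uniform.

Except with probability $\varepsilon'$, the min-entropy of $x$ given $z$ is at least $(C_2-1.001)d$. With a fresh seed, (E1) extracts at least $(C_2-1.01)d$ further bits from $x$. The total error is at most $5\varepsilon'$. Discard any surplus bits. ∎

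Fix an absolute integer $b\geq 100$ such that seeds of $b\log q$ bits suffice in Lemma 5 when $\nu\le q^3$ and $\varepsilon=q^{-3}$. Put
$$s=q^b,\qquad a_0=s^{100},$$
and choose $c_0$ so that $a_0\le\sqrt k$.

Let $N$ be a power of two with $a_0\le N\le16k$. Define
$$a_j=\min\{N,\,2^{\lfloor1.01\log a_{j-1}\rfloor}\},$$
stopping at the first index $\ell$ with $a_\ell=N$. Then $\ell=O(L)$.

Identify $[N]$ with $[n]\times[s]$, where $n=N/s$, and call the sets $\{i\}\times[s]$ *groups*. A vector $v\in\mathbb R^N$ is *balanced*, with weights $p_i\ge0$, if $v_{i,y}^2\le p_i/s$ for all $i,y$ and $\sum_i p_i\le1$.

**Lemma 6.** There are explicit partitions $\mathcal P_0,\dots,\mathcal P_\ell$ of $[N]$, where $\mathcal P_j$ has $2N/a_j$ possibly empty *buckets* of size at most $a_j$, with the following property. Every balanced $v$ is a sum
$$v=v_0+\dots+v_\ell+e$$
of disjointly supported vectors such that $|e|\le1/q$ and:

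- **(a)** $|1_Pv_j|^2\le2a_t/N$ for all $t\ge j$ and $P\in\mathcal P_t$;
- **(b)** for $j\ge1$, $v_j$ has at most $a_j^{1/20}$ nonzero entries in each bucket of $\mathcal P_j$;
- **(c)** if all $p_i\le q^2/n$, then $v_1=\dots=v_\ell=0$.

*Proof.* For $j<\ell$, take the extractor $[n]\times[s]\to[N/a_j]$ of Lemma 5 with $d=\lceil0.98\log a_j\rceil$ and $\varepsilon=q^{-3}$. This is allowed because $\log(N/a_j)\le\log n-0.99\log a_j\le\log n-1.01d$. For $j=\ell$, take the constant map. Cutting each fibre into as few pieces of size at most $a_j$ as possible gives at most $2N/a_j$ buckets.

Give the coordinate $(i,y)$ weight $p_i/s$. Its *level* is the least $j<\ell$ with $p_i\le a_j^{0.98}/n$, or $\ell$ if there is no such $j$.

Fix $t<\ell$. The $p_i$ of level at most $t$ are dominated by a probability distribution on $[n]$ with atoms at most $a_t^{0.98}/n$. Feed this distribution to the $t$-th extractor. Call a fibre heavy if its probability exceeds $2a_t/N$, which is twice the uniform value. By the extractor property, the heavy fibres have total probability at most $2q^{-3}$. Discard the coordinates of level at most $t$ that lie in them.

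Do this for every $t<\ell$. Let $e$ be the discarded part of $v$, and let $v_j$ be the remaining part of level $j$. Then $|e|^2\le2\ell q^{-3}\le q^{-2}$. The remaining coordinates of level at most $t$ have total weight at most $2a_t/N$ in each bucket of $\mathcal P_t$; for $t=\ell$ this is trivial. This proves (a).

A coordinate of level $j\ge1$ has weight greater than $a_{j-1}^{0.98}/N$. So a bucket of $\mathcal P_j$ retains at most $2a_j/a_{j-1}^{0.98}\le2a_j^{0.03}$ of them, which proves (b). In (c), every coordinate has level 0. ∎

## 4. One subspace: proof of Theorem 2

The following matrix flattens sparse vectors modulo its row space.

**Lemma 7.** Let $K=2^r-1\le q$ with $r\ge1$, and let $a\in[a_0,16k]$ be a power of two. There is an explicit matrix $J$ with $a$ columns, at most $a/K$ rows and $\|J\|^2\le2K$, such that every $v$ with at most $a^{1/20}$ nonzero entries satisfies
$$\|v-J^TJv\|_{(4)}\le CK^2|v|,\qquad|Jv|^2\le2|v|^2.$$

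*Proof.* Let $M$ be the largest power of $2^r$ not exceeding $a$. Then $M\ge a/(2K)\ge\sqrt a$, and $K$ divides $M-1$. Let $\mathcal H\subset\mathbb F_M^*$ be the subgroup of index $K$, and put
$$J_0=|\mathcal H|^{-1/2}\big((-1)^{\operatorname{Tr}(zx)}\big)_{z\in\mathcal H,\ x\in\mathbb F_M}.$$
Its columns are unit vectors. Its rows are orthogonal, with squared norm at most $2K$. Let $J$ be the direct sum of $a/M$ copies of $J_0$.

Expand $1_{\mathcal H}$ in the $K$ multiplicative characters $\chi$ that are trivial on $\mathcal H$, setting $\chi(0)=0$ for all of them. This gives
$$(J_0^TJ_0v-v)(x)=\frac1{M-1}\sum_\chi g(\chi)\,\overline{S_\chi(x)},\qquad S_\chi(x)=\sum_yv_y\chi(x+y).$$
The Gauss sum $g(\chi)$ has modulus $\sqrt M$ for nontrivial $\chi$, and modulus 1 for the trivial character. Suppose $v$ has $m\le a^{1/20}\le M^{1/4}$ nonzero entries.

For nontrivial $\chi$, expand $\sum_x|S_\chi(x)|^4$ over quadruples $(y_1,\dots,y_4)$. If some $y_i$ occurs exactly once, Weil's bound [LN, Theorem 5.41] gives
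$$\Big|\sum_x\chi(x+y_1)\chi(x+y_2)\bar\chi(x+y_3)\bar\chi(x+y_4)\Big|\le3\sqrt M.$$
All other quadruples consist of two equal pairs. Hence
$$\sum_x|S_\chi(x)|^4\le(3M+3m^2\sqrt M)|v|^4\le6M|v|^4.$$
For the trivial character, $|S_\chi(x)|\le\sqrt m\,|v|$.

By the triangle inequality, $J_0^TJ_0v-v$ has $\ell_4$ norm at most $4KM^{-1/4}|v|$. Summing fourth powers over the copies and using $a/M\le2K$ proves the first estimate. The second follows from Hölder's inequality, since $\|v\|_{(4/3)}\le(m/a)^{1/4}|v|$ and $K^2(m/a)^{1/4}=o(1)$. ∎

Theorem 2 is the case $N_0=k$ of the next result.

**Proposition 8.** For $2^{-\sqrt{\log q}}\le\eta\le1/2$ and $a_0\le N_0\le4k$, there is an explicit $X\subset\mathbb R^{N_0}$ of codimension at most $\eta N_0$ with $\Delta(X)\le\eta^{-C}\sqrt L$.

*Proof.* Take a power of two $N\in[2N_0,4N_0)$ and the partitions of Lemma 6.

*Construction.* Lemma 3(1), with $\eta/24$ in place of $\eta$, gives $H$-flattening subspaces in lengths $s$ and $a_0$, where $H=\eta^{-C}$. Place a copy on every group and on every bucket of $\mathcal P_0$, using a coordinate projection of the subspace when the bucket is short. The sum $Y_0$ of these copies has dimension at most $\eta N/8$.

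Let $K$ be the least number of the form $2^r-1$ that is at least $16\ell/\eta$. Both $H$ and $K$ are $q^{o(1)}$. For $1\le j\le\ell$, let $J_j$ apply the matrix of Lemma 7 to each bucket of $\mathcal P_j$, omitting unused columns. Together the $J_j$ have at most $2\ell N/K\le\eta N/8$ rows.

We next select coordinates and signs so that the stack of the $J_j$ has small norm. For $i\in[N]$ and $\xi\in\{\pm1\}^\ell$, put
$$c(i,\xi)=(\xi_1J_1e_i,\dots,\xi_\ell J_\ell e_i),$$
where $e_i$ is the $i$-th coordinate vector. If $\xi$ is uniform and $i$ is uniform in any set of at least $N/2$ indices, then
$$\mathbb E\,cc^T\preceq\frac2N\bigoplus_jJ_jJ_j^T\preceq\frac{4K}NI.$$
So we can apply Lemma 4 with $\sigma=4K/N$ for $N_0$ steps, each time finding an unused $i$ and a suitable $\xi$ by exhaustive search. Let $S$ be the set of selected indices.

Absorb the selected signs into the columns of the $J_j$. This preserves the estimates of Lemma 7. The stacked matrix $J$, restricted to the columns in $S$, now satisfies $\|J_S\|^2\le8K$. Define
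$$X=\{x\in\mathbb R^S:\ x\perp Y_0,\ J_1x=\dots=J_\ell x=0\}.$$
Its codimension in $\mathbb R^S$ is at most $\eta N/4\le\eta N_0$.

*Distortion.* Fix a unit vector $x\in X$. We compute norms in $\mathbb R^N$, which only decreases $\|x\|_{(1)}$.

Let $|u|\le1$. Flattening on each group shows that $u\equiv Hv$ modulo $Y_0$, where $v$ is balanced with weights $p_i=\sum_yu_{i,y}^2$. Decompose $v$ by Lemma 6. By (a), flattening on the buckets of $\mathcal P_0$ replaces $v_0$ by a vector of $(\infty)$-norm at most $2H$. Therefore
$$\langle x,u\rangle\le2H^2\|x\|_{(1)}+H/q+H\langle x,v_1+\dots+v_\ell\rangle.\tag{3}$$
By (c), the last term vanishes if $\|u\|_{(\infty)}\le q$.

Apply (3) first with $u=x$. The last inner product equals $\langle x,f\rangle$, where
$$f=1_S\sum_{j=1}^\ell(v_j-J_j^TJ_jv_j).$$
By (b), Lemma 7 applies to $v_j$ on every bucket of $\mathcal P_j$. Since $\sum_j|v_j|^2\le1$,
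$$|f|\le1+\|J_S\|\Big(\sum_j|J_jv_j|^2\Big)^{1/2}\le5\sqrt K.$$
Using (a) as well,
$$\|v_j-J_j^TJ_jv_j\|_{(4)}^4\le N\cdot\frac{2N}{a_j}\cdot\frac{CK^8}{a_j}\Big(\frac{2a_j}N\Big)^2\le C'K^8.\tag{4}$$
Thus $\|f\|_{(4)}\le C\ell K^2$.

Obtain $f'$ from $f$ by deleting the entries of modulus greater than $q/\sqrt N$. Then $|f-f'|\le\|f\|_{(4)}^2/q\le q^{-1+o(1)}$. Apply (3) again with $u=f'/(5\sqrt K)$, for which the last term vanishes. The two applications together give
$$1\le12H^3\sqrt K\,\|x\|_{(1)}+q^{-1+o(1)}.$$
Hence $\Delta(X)\le24H^3\sqrt K\le\eta^{-C}\sqrt L$. ∎

## 5. Controlling the orthogonal complement

The complement of the subspace just constructed contains sparse vectors, so a splitting needs a further argument.

**Lemma 9.** For $a_0\le a\le k$ there is an explicit isometry $\Psi:\mathbb R^a\to\mathbb R^{4a}$ such that:

1. $\|\Psi v\|_{(4)}\le C|v|$ whenever $v$ has at most $a^{1/20}$ nonzero entries;
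2. every $v$ equals $\Psi^Tf$ for some $f$ with $\|f\|_{(\infty)}\le C\sqrt L\,|v|$.

*Proof.* Put $M=4a$. By Proposition 8, take $X\subset\mathbb R^M$ with $\dim X\ge2a$ and $\Delta(X)\le C\sqrt L$. Any isometry into $X$ satisfies (2): flatten $\Psi v$ modulo $X^\perp$. We choose the columns $\psi_1,\dots,\psi_a\in X$ in turn to obtain (1).

At step $t$, let $P$ be the projection onto the orthogonal complement in $X$ of the earlier columns. Put $\phi=P\xi/\sqrt M$, where $\xi$ is a vector of 400-wise independent uniform signs from a sample space of polynomial size [Va, Ch. 3]. Consider three events.

- Since $|\phi|\le1$ and $\mathbb E|\phi|^2\ge1/4$, we have $|\phi|^2\ge1/8$ with probability at least $1/8$.
- Since $\mathbb E\|\phi\|_{(4)}^4\le3$, we have $\|\phi\|_{(4)}\le3$ with probability at least $26/27$.
- For fixed $z$, Khinchine's inequality for the 400th moment gives $|\langle\phi,z\rangle|\le M^{-0.49}|z|$, except with probability $O(M^{-4})$. So with probability $1-o(1)$ this holds for all coordinate vectors $z$ and all entrywise products $z=\psi_i\psi_j\psi_l$ with $i,j,l<t$.

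Search for a $\xi$ for which all three events hold, and set $\psi_t=\phi/|\phi|$. Then $\|\psi_t\|_{(4)}\le9$, and the entries of $\psi_t$ have modulus at most $3M^{-0.49}$. In particular $|\psi_i\psi_j\psi_l|\le9M^{-0.98}$, so
$$M|\langle\psi_t,\psi_i\psi_j\psi_l\rangle|\le27M^{-0.47}\qquad(i,j,l<t).$$

Let $v$ be a unit vector as in (1), and put $\beta=\max_t\|\sum_{i\le t}v_i\psi_i\|_{(4)}$. Apply the inequality
$$(x+y)^4\le x^4+4x^3y+8x^2y^2+3y^4$$
coordinatewise to consecutive partial sums, and add. We obtain
$$\beta^4\le108M^{-0.47}\Big(\sum_i|v_i|\Big)^4+C\beta^2+C.$$
The first term is at most $108M^{-0.47}a^{0.1}\le1$, so $\beta\le C$. ∎

Put $\|f\|_*=\|f\|_{(4/3)}+|f|/q$, and note that $\|f\|_{(1)}\le\|f\|_*\le2|f|$. For a power of two $N\in[a_0,k]$, with $\ell$ as in §3, put
$$n_1=N/h^b,\qquad N_1=C_3(\ell+1)^2N,\qquad C_3=2h^{100b}.$$

**Proposition 10.** There is an explicit subspace $R\subset\mathbb R^{n_1}\times\mathbb R^{N_1}$ such that
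$$|u|\le CL^2\|f\|_*\qquad\text{for all }(u,f)\in R\cup R^\perp.$$

*Proof.* We compose three dual pairs.

*First layer.* Take $N/s$ copies of the pair of type $(s/h^b,s)$ from Lemma 3. Every unit vector $u\in\mathbb R^{n_1}$ then has, for each sign, a representative $Cv$ with $v\in\mathbb R^N$ balanced.

*Second layer.* Use an array of cells $(i,t)\in\{0,\dots,\ell\}^2$, each holding a vector of $\mathbb R^N$. For any decomposition $z=z_0+\dots+z_\ell$, declare the array with $z_i$ in cell $(i,t)$ to be a $+$representative of $z$. Declare the array with $z_t$ in cell $(i,t)$ to be a $-$representative. This is a dual pair because
$$\sum_{i,t}\langle z_i,z'_t\rangle=\Big\langle\sum_iz_i,\sum_tz'_t\Big\rangle.$$

*Third layer.* For $j\ge1$, let $U_j:\mathbb R^N\to\mathbb R^{8N}$ be the isometry that applies Lemma 9, with $a=a_j$, on each bucket of $\mathcal P_j$. Short buckets are padded with zeros. In a cell $(i,t)\ne(0,0)$, use the pair
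$$\begin{aligned}R_+&=\{(z,U_iz)\},&R_-&=\{(U_i^Tf,f)\}&&\text{if }i\ge t,\\R_+&=\{(U_t^Tf,f)\},&R_-&=\{(z,U_tz)\}&&\text{if }i<t.\end{aligned}$$
In cell $(0,0)$, use the pair of type $(a_0,h^{100b}a_0)$ from Lemma 3 on each bucket of $\mathcal P_0$. Pad the output of every cell to length $C_3N$.

Decompose a balanced $v$ by Lemma 6. We claim that in cell $(i,t)$, the vector $v_i$ has a $+$representative and $v_t$ has a $-$representative, each of $(4)$-norm at most $C\sqrt L$.

Suppose $i\ge t$ and $i\ge1$. By Lemma 6(a), both $v_i$ and $v_t$ have squared norm at most $2a_i/N$ on every bucket of $\mathcal P_i$. Apply Lemma 9(1) to $v_i$, which is sparse on these buckets by Lemma 6(b). Apply Lemma 9(2) to $v_t$. Summing over buckets as in (4) proves the claim. The case $i<t$ is symmetric. The case $(0,0)$ follows from Lemmas 3(2) and 6(a).

In every cell, the error $e$ has representatives of both signs with Euclidean norm at most $C|e|$. In the second layer take $z_0=v_0+e$ and $z_j=v_j$ for $j\ge1$. It follows that, in the composed pair, every $u$ has a representative of each sign of the form $g+g'$, where
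$$\|g\|_{(4)}\le C(\ell+1)\sqrt L\,|u|,\qquad|g'|\le C\sqrt{\ell+1}\,|u|/q.$$

Let $R$ be the $+$ subspace of the composed pair. If $(u,f)\in R$, a $-$representative of $u$ gives $|u|^2=\langle f,g+g'\rangle$. If $(u,f)\in R^\perp$, a $+$representative gives $|u|^2=-\langle f,g+g'\rangle$. Hölder's inequality finishes both cases. ∎

Proposition 10 controls only the coordinates $u$. We gain control of the whole vector by storing its parity checks in those coordinates.

**Proposition 11.** If $N_1\le k$, there are explicit subspaces $X'\subset X\subset\mathbb R^{N_1}$ with
$$\Delta(X)\le L^C,\qquad\Delta(X'^\perp)\le L^C,\qquad\dim X-\dim X'\ge N_1/L^C.$$

*Proof.* Let $K=CL^2$ be the constant of Proposition 10, and put $\lambda=1/(4K)$. By Proposition 8 there is an explicit $(n_1/4)\times N_1$ matrix $A$ with orthonormal rows whose row space is $L^C$-flattening.

Write $u=(u_1,u_2,u_3)$, with blocks of lengths $n_1/4$, $n_1/4$ and $n_1/2$. Define
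$$W=\{(u,f)\in R:u_1=\lambda Af\},\qquad W'=\{(u,f)\in W:u_3=0\},$$
$$\pi(u,f)=f+\lambda A^Tu_2,\qquad X=\pi W,\qquad X'=\pi W'.$$

For $x=\pi(u,f)$ with $(u,f)\in W$, we have $|u|\le K\|f\|_*\le K\|x\|_*+|u|/2$. Hence
$$|u|\le2K\|x\|_*,\qquad|Ax|\le|u_1|/\lambda+\lambda|u_2|\le10K^2\|x\|_*.\tag{5}$$
By (2), $|x|\le L^C\|x\|_*$. Since $L^C/q=o(1)$, Hölder's inequality gives
$$|x|\le2L^C\|x\|_{(4/3)}\le2L^C\|x\|_{(1)}^{1/2}|x|^{1/2}.$$
This proves the bound on $\Delta(X)$.

A vector $y$ is orthogonal to $X'$ exactly when $\pi^Ty=(0,\lambda Ay,0,y)$ lies in
$$W'^\perp=R^\perp+\{(w_1,0,w_3,-\lambda A^Tw_1):w_1,w_3\text{ arbitrary}\}.$$
Equivalently,
$$y=g+\lambda A^Tw_1\quad\text{for some }(w,g)\in R^\perp\text{ with }w_2=\lambda A(g+\lambda A^Tw_1).\tag{6}$$
As before, $|w|\le2K\|y\|_*$, and so $|Ay|=|w_2|/\lambda\le8K^2\|y\|_*$. The same argument now bounds $\Delta(X'^\perp)$.

The bounds on $|u|$ and $|w|$ show that $\pi|_W$ and the parametrization (6) are injective. Therefore
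$$\dim X+\dim X'^\perp\ge\Big(\dim R-\frac{n_1}4\Big)+\Big(\dim R^\perp-\frac{n_1}4\Big)=N_1+\frac{n_1}2.$$
So $\dim X-\dim X'\ge n_1/2\ge N_1/L^C$. ∎

## 6. Sign matrices: proof of Theorem 1

### Bounded entries

The next lemma freezes entries during a walk, as in discrepancy algorithms [LM]. It controls the error by the regularized barrier potential of [ALO].

**Lemma 12.** Let $V,V'\subset\mathbb R^m$ have the same even dimension $d\ge2$, and let $0<\varepsilon\le1/3$. In time polynomial in $m/\varepsilon$ one can compute $m\times m$ matrices $O$ and $T$ such that $O$ maps $V$ isometrically onto $V'$, $O$ vanishes on $V^\perp$, and
$$\|T-O\|\le5\varepsilon,\qquad\max_{i,j}|T_{ij}|\le\frac{C\sqrt m}{d\varepsilon^2}.$$

*Proof.* Fix an orthonormal basis of $V$, and partition the edges of the complete graph on this basis into $d-1$ perfect matchings. Choose one matching uniformly and give its edges pairwise independent uniform signs, from a polynomial-size sample space closed under negation. This defines a skew-symmetric orthogonal map $W$ of $V$, which we extend by zero on $V^\perp$. For every matrix $S$,
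$$\mathbb E\langle W,S\rangle^2=\frac1{d-1}\sum_{i<j\le d}(S_{ij}-S_{ji})^2\le\frac4d\|S\|_{HS}^2,\tag{7}$$
where the middle expression is written in the chosen basis. All other entries below refer to the standard basis.

*The walk.* Put $\delta=\varepsilon/(4m)$ and $\theta=136m/(d\varepsilon^2)$. Let $M_0$ be $\varepsilon$ times any partial isometry from $V$ onto $V'$. We will choose values $W_t$ of $W$ and set
$$M_{t+1}=M_t+\delta M_tW_t.$$
Since $W_t$ is skew-symmetric and orthogonal on $V$, the matrix $M_t$ is $\rho_t=\varepsilon(1+\delta^2)^{t/2}$ times a partial isometry from $V$ onto $V'$. Stop as soon as $\rho_t\ge1$. The quantities $\delta^2\rho_t^2=\rho_{t+1}^2-\rho_t^2$ then sum to at most 2.

We maintain a decomposition $M_t=M_0+T_t+Z_t$, with $T_0=Z_0=0$. Let $\Omega$ be the set of positions where $|(T_t)_{ij}|\ge\theta/\sqrt m$. The part $D$ of the increment $\delta M_tW_t$ supported on $\Omega$ is added to $Z_t$, and the rest is added to $T_t$. So the entries of $T_t$ never exceed $\theta/\sqrt m+\delta$ in modulus.

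*The potential.* Write $\hat Z=\begin{pmatrix}0&Z\\Z^T&0\end{pmatrix}$ and
$$\Phi(Z)=\min_{u>\|Z\|}\Big(u+\frac{\varepsilon^2}{2m}\operatorname{tr}(u-\hat Z)^{-1}\Big).$$
Then $\|Z\|\le\Phi(Z)$ and $\Phi(0)=2\varepsilon$. We show that, as long as $\Phi(Z_t)\le3\varepsilon$, some choice of $W_t$ increases $\Phi$ by at most $\varepsilon\delta^2\rho_t^2/2$. By induction, this keeps $\Phi\le3\varepsilon$ throughout.

We have $\|T_t\|\le3$, so $\Omega$ has at most $9m/\theta^2$ positions in each row and column. At the minimizing $u$, the matrix $G=(u-\hat Z_t)^{-1}$ satisfies $\operatorname{tr}G^2=2m/\varepsilon^2$. Since $\|D\|\le\|D\|_{HS}\le\delta\sqrt m$, we have $\|G\|\|D\|\le1/2$. The resolvent expansion therefore gives
$$\tfrac12\big[(G^{-1}-\hat D)^{-1}+(G^{-1}+\hat D)^{-1}\big]\preceq G+2G\hat DG\hat DG.$$
As $D$ and $-D$ have the same distribution,
$$\mathbb E\,\Phi(Z_t+D)-\Phi(Z_t)\le\frac{\varepsilon^2}m\,\mathbb E\|G\hat DG^{1/2}\|_{HS}^2.$$

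By (7), the covariance of $D$, viewed as a vector in $\mathbb R^\Omega$, is at most $4\delta^2\rho_t^2/d$ times the identity. Let $\hat\Omega\subset[2m]^2$ be the symmetric set of positions corresponding to $\Omega$. Cauchy–Schwarz in each row of $\hat\Omega$ gives
$$\mathbb E\|G\hat DG^{1/2}\|_{HS}^2\le\frac{8\delta^2\rho_t^2}d\sum_{(i,j)\in\hat\Omega}(G^2)_{ii}G_{jj}\le\frac{8\delta^2\rho_t^2}d\cdot\frac{3\sqrt m}\theta(\operatorname{tr}G^2)^{3/2}.$$
The expected increase of $\Phi$ is thus at most $68m\delta^2\rho_t^2/(d\theta\varepsilon)=\varepsilon\delta^2\rho_t^2/2$. We find a suitable $W_t$ by searching the sample space.

At the end, take $O=M_t/\rho_t$ and $T=T_t$. Then $\|T-O\|\le\varepsilon+3\varepsilon+\delta^2\le5\varepsilon$. ∎

### Rounding to signs

Let $m$ be a multiple of $32r$. Divide $[m]$ into consecutive *strings*, each consisting of $r$ consecutive *segments* of 32 coordinates. To each string attach the unit vector supported on it whose entries on the $i$-th segment are proportional to $2^{-i}$. Let $P$ be the orthogonal projection onto the span of these vectors.

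We round so that the error is almost invisible to $P$ from both sides. This is a two-sided form of noise shaping with geometric weights [CG].

**Lemma 13.** Given an $m\times m$ matrix $T$ with entries in $[-1/2,1/2]$, one can compute in polynomial time a sign matrix $B$ with
$$\|B-T\|\le C\sqrt m,\qquad\|P(B-T)\|,\ \|(B-T)P\|\le C2^{-r}\sqrt m.$$

*Proof.* Index $32\times32$ blocks by pairs of segments. Let $I^-$ be the predecessor of the segment $I$ in its string; terms involving a nonexistent predecessor are omitted. Let $\Pi$ be the $32\times32$ matrix with all entries $1/32$. Let $\mathcal D$ have identity diagonal blocks, blocks $-2\Pi$ in the positions $(I,I^-)$, and zeros elsewhere.

Then $\|\mathcal D\|\le3$. If $w$ is the vector attached to a string, $w^T\mathcal D$ agrees with $w^T$ on the last segment of that string and vanishes elsewhere. Hence $\|P\mathcal D\|\le2^{1-r}$. It therefore suffices to find a sign matrix of the form
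$$B=T+\mathcal DE\mathcal D^T\qquad\text{with }\|E\|\le C\sqrt m.$$

Blockwise, this equation reads $B_{IJ}=\tilde T_{IJ}+E_{IJ}$, where
$$\tilde T_{IJ}=T_{IJ}-2\Pi E_{I^-J}-2E_{IJ^-}\Pi+4\Pi E_{I^-J^-}\Pi.$$
Choose the blocks in increasing order of $J$, and for fixed $J$ in increasing order of $I$. We require every row sum and column sum of every $E_{IJ}$ to have modulus at most 2. The entries of $\tilde T_{IJ}$ then have modulus at most $\frac12+\frac{4+4+8}{32}=1$.

A matrix with entries in $[0,1]$ is a convex combination of $0/1$ matrices whose row and column sums are floors or ceilings of its own. This follows from the total unimodularity of bipartite incidence matrices. After rescaling to $[-1,1]$, it shows that $0$ is a convex combination of the admissible values of $E_{IJ}$. We can therefore make any prescribed linear functional of $E_{IJ}$ nonpositive, by a search of constant size.

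View the $J$-th block column of $E$ as a vector $c_J\in\mathbb R^{32m}$. Let $Q_J$ be the matrix given by Lemma 4 with $\sigma=4096$. Choose each $E_{IJ}$ so that its cross term in $c_J^TQ_Jc_J$ with the earlier blocks of this column is nonpositive. Since $\|E_{IJ}\|_{HS}^2\le4096$, we get $c_J^TQ_Jc_J\le4096\operatorname{tr}Q_J\le\sigma$.

By Lemma 4, the matrix with columns $c_J$ has norm at most $C\sqrt m$. After a permutation of columns, $E$ consists of 32 submatrices of that matrix placed side by side. Hence $\|E\|\le C\sqrt m$. ∎

### Proof of Theorem 1

Let $K=L^C$ be the bound in Proposition 11. Put $r=\lceil C_4\log K\rceil$, where the absolute constant $C_4$ will be chosen last. Let $m$ be the least multiple of $32r$ with $m\ge k$.

Choose the largest power of two $N\ge a_0$ for which $n:=N_1\le k/(32r)$. Doubling $N$ increases $\ell$ by at most one, so $n\ge k/(256r)$. Let $\Gamma$ be the $n\times m$ matrix whose rows are the vectors attached to the first $n$ strings, and let $F$ be its row space. These rows are disjointly supported unit vectors, and they involve only the first $k$ coordinates. In particular,
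$$\|\Gamma a\|_{(1)}\le C\sqrt r\,\|a\|_{(1)}.\tag{8}$$

*A real model for $B$.* Take $X'\subset X\subset\mathbb R^n$ from Proposition 11. Enlarge $X'$ inside $X$, and choose $X''\subset X$ orthogonal to $X'$, so that both $X'$ and $X''$ have even dimension at least $n/(3K)$. The enlarged $X'$ is still $K$-flattening.

By Proposition 8, take a $(Kr)^C$-flattening $Y_0\subset\mathbb R^m$ with $\dim Y_0\le\dim X''$. Choose $Y\subset F^\perp$ containing $P_{F^\perp}Y_0$, with $\dim Y=\dim X''$.

Let $O_0$ be any partial isometry from $\Gamma^TX'$ onto itself, and let $O_1$ be any partial isometry from $Y$ onto $\Gamma^TX''$. Put
$$O=O_0+O_1+O_1^T.$$
Since $\Gamma O_1^T=0$, for every $a\in\mathbb R^m$ we have $\Gamma Oa\in X$ and
$$|P_{X'}\Gamma a|^2+|P_Ya|^2=|\Gamma Oa|^2\le K^2\|\Gamma Oa\|_{(1)}^2.$$
By (2) for $X'$,
$$|\Gamma a|\le K\|\Gamma a\|_{(1)}+2K|P_{X'}\Gamma a|.$$
Also $|P_{Y_0}a|\le|\Gamma a|+|P_Ya|$, because $Y_0\subset F\oplus Y$. Combining these bounds with (8) and with (2) for $Y_0$ gives
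$$|a|\le K'\big(\|a\|_{(1)}+\|\Gamma Oa\|_{(1)}\big),\qquad K'=(Kr)^C.\tag{9}$$
The matrix $O^T$ has the same form as $O$, so it also satisfies (9).

*Passing to signs.* Choose $O_0$ and $O_1$ by Lemma 12, with $\varepsilon=1/(60K')$. We obtain a matrix $T$ with $\|T-O\|\le1/(4K')$ and entries of modulus at most $\theta/\sqrt m$, where $1\le\theta\le(Kr)^C$.

Apply Lemma 13 to $\tau T$, where $\tau=\sqrt m/(2\theta)$. The resulting sign matrix $B$ satisfies $\|B\|\le C\sqrt k$ and
$$\|\Gamma(B/\tau-O)\|,\ \|\Gamma(B^T/\tau-O^T)\|\le\frac1{4K'}+C\theta2^{-r}\le\frac1{2K'}.$$
The last inequality holds when $C_4$ is large enough, since $\theta K'\le(Kr)^C$ with $C$ independent of $C_4$. So (9) holds for both $B/\tau$ and $B^T/\tau$, with constant $2K'$.

Finally, delete the last $m-k$ rows and columns of $B$. For $a\in\mathbb R^k$ this changes neither $\Gamma Ba$ nor $\Gamma B^Ta$. By (8), and since $Kr\le L^C$,
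$$|a|\le L^C\big(\|a\|_{(1)}+k^{-1/2}\|Ba\|_{(1)}\big),\qquad|a|\le L^C\big(\|a\|_{(1)}+k^{-1/2}\|B^Ta\|_{(1)}\big).$$
The two expressions in parentheses are exactly $2\|aA\|_{L_1^{2k}}$ for the two matrices $A$ in (1). This proves the lower bound. The upper bound follows from $\|B\|\le C\sqrt k$. ∎

## 7. Numerical precision

Every search above runs over polynomially many candidates. Flat representatives and the decomposition in Lemma 6 are used only in the analysis and are never computed.

Irrational numbers enter only through normalizations, orthonormal bases and the minimizer in $\Phi$. Each loop has polynomially many steps, and each step amplifies numerical error by at most a polynomial factor. Every threshold in a search may be relaxed by a constant factor, at the cost of changing constants. Polynomially many bits of precision therefore suffice.

The matrices $U_j$ and $A$ in §5, and $T$ in §6, may be replaced by close rational approximations. The identities defining the dual pairs and (6) hold for arbitrary matrices, and the norm estimates are stable under such a replacement. The final outputs are exact: a sign matrix in Theorem 1, and a system of rational linear equations in Theorem 2.

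## References

- [AEL] N. Alon, J. Edmonds, M. Luby, *Linear time erasure codes with nearly optimal recovery*, FOCS 1995.
- [ALO] Z. Allen-Zhu, Z. Liao, L. Orecchia, *Spectral sparsification and regret minimization beyond matrix multiplicative updates*, STOC 2015.
- [AM] S. Artstein-Avidan, V. Milman, *Logarithmic reduction of the level of randomness in some probabilistic geometric constructions*, J. Funct. Anal. 235 (2006).
- [Bh] V. Bhattiprolu, *Inapproximability of $\ell_1\to\ell_2$ subspace distortion*, arXiv:2611.22531.
- [BSS] J. Batson, D. Spielman, N. Srivastava, *Twice-Ramanujan sparsifiers*, SIAM J. Comput. 41 (2012).
- [CG] E. Chou, C. S. Güntürk, *Distributed noise-shaping quantization I*, Constr. Approx. 44 (2016).
- [GLR] V. Guruswami, J. Lee, A. Razborov, *Almost Euclidean subspaces of $\ell_1^N$ via expander codes*, Combinatorica 30 (2010).
- [GLW] V. Guruswami, J. Lee, A. Wigderson, *Euclidean sections of $\ell_1^N$ with sublinear randomness and error-correction over the reals*, RANDOM 2008.
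- [GUV] V. Guruswami, C. Umans, S. Vadhan, *Unbalanced expanders and randomness extractors from Parvaresh–Vardy codes*, J. ACM 56 (2009).
- [GW] O. Goldreich, A. Wigderson, *Tiny families of functions with random properties*, Random Structures Algorithms 11 (1997).
- [In] P. Indyk, *Uncertainty principles, extractors, and explicit embeddings of $\ell_2$ into $\ell_1$*, STOC 2007.
- [IS] P. Indyk, S. Szarek, *Almost-Euclidean subspaces of $\ell_1^N$ via tensor products*, RANDOM 2010; arXiv:1001.0041.
- [Ka] B. Kashin, *Diameters of some finite-dimensional sets and classes of smooth functions*, Izv. Akad. Nauk SSSR Ser. Mat. 41 (1977).
- [LM] S. Lovett, R. Meka, *Constructive discrepancy minimization by walking on the edges*, FOCS 2012.
- [LN] R. Lidl, H. Niederreiter, *Finite Fields*, 2nd ed., Cambridge University Press, 1997.
- [LS] S. Lovett, S. Sodin, *Almost Euclidean sections of the $N$-dimensional cross-polytope using $O(N)$ random bits*, Commun. Contemp. Math. 10 (2008).
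- [LV] Yu. Lyubarskii, R. Vershynin, *Uncertainty principles and vector quantization*, IEEE Trans. Inform. Theory 56 (2010).
- [MPT] S. Mendelson, A. Pajor, N. Tomczak-Jaegermann, *Reconstruction and subgaussian operators in asymptotic geometric analysis*, Geom. Funct. Anal. 17 (2007).
- [Sc] G. Schechtman, *Special orthogonal splittings of $L_1^{2k}$*, Israel J. Math. 139 (2004); arXiv:math/0301275.
- [Sh] P. Shor, *Scheme for reducing decoherence in quantum computer memory*, Phys. Rev. A 52 (1995).
- [Va] S. Vadhan, *Pseudorandomness*, Found. Trends Theor. Comput. Sci. 7 (2012).
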